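\documentclass[english]{article}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{babel}

\theoremstyle{plain}
\newtheorem*{thm*}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\ric}{\mathrm{Ric}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\hd}{\mathrm{hd}}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\title{The bottom of the spectrum and the handles of complete Riemannian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every open manifold of dimension $n\geq3$ we compute the supremum of the bottom of the spectrum over all complete non-collapsed metrics with $\ric\geq-(n-1)$. It equals $(n-1)^{2}/4$ if the manifold can be built from handles of index at most $n-2$, and $n-2$ otherwise. This strengthens Li and Wang's theorem on connectedness at infinity for such metrics and gives a converse. For manifolds of finite topological type and dimension at least five, we also determine which ones carry metrics with non-parabolic ends satisfying the hypotheses of Vieira's vanishing theorem for $L^{2}$ harmonic one-forms.
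\end{abstract}

\section{Introduction}

A basic question about a non-compact Riemannian manifold is how much of its topology is decided by the Ricci curvature and the spectrum. In this paper $M^{n}$ is a connected smooth manifold without boundary of dimension $n\geq3$, and \emph{open} means non-compact.

The bottom of the spectrum of a complete metric on $M$ is
\[
\lambda_{1}=\inf_{\phi\in C_{c}^{\infty}(M)}\frac{\int_{M}|\nabla\phi|^{2}}{\int_{M}\phi^{2}}.
\]
Cheng showed that $\ric\geq-(n-1)$ implies $\lambda_{1}\leq(n-1)^{2}/4$, which is the value for hyperbolic space \cite{C}. Following work of Witten and Yau \cite{WY} and X.~Wang \cite{XW} on conformally compact manifolds, Li and Wang used harmonic one-forms to show that a large $\lambda_{1}$ restricts the topology at infinity.

\begin{thm*}[Li-Wang \cite{LW2001}]
Let $M^{n}$ be complete with $\ric\geq-(n-1)$ and $\lambda_{1}\geq n-2$. Then either $M$ has only one end of infinite volume, or $\lambda_{1}=n-2$ and $M=\R\times N$ with $N$ compact and metric $dt^{2}+\cosh^{2}t\,g_{N}$.
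\end{thm*}

The method extends to manifolds with a weighted Poincar\'e inequality
\begin{equation}
\int_{M}q\phi^{2}\leq\int_{M}|\nabla\phi|^{2}\qquad\text{for all }\phi\in C_{c}^{\infty}(M),\label{eq:wpi}
\end{equation}
where $q$ is a continuous function \cite{LW2006,Lam}. Vieira's version needs no condition on the weight.

\begin{thm*}[Vieira \cite{V}]
Let $M^{n}$ be complete and open. If (\ref{eq:wpi}) holds and $\ric\geq-aq$ with $0<a<\frac{n}{n-1}$, then every $L^{2}$ harmonic one-form on $M$ vanishes.
\end{thm*}

By Li and Tam \cite{LT}, such a manifold has at most one non-parabolic end.

These theorems leave two questions. Is the number of ends the only restriction? Do new restrictions appear as $\lambda_{1}$ increases from $n-2$ towards Cheng's bound? We answer both.

A function is \emph{exhausting} if it is proper and bounded below. The \emph{handle dimension} $\hd(M)$ is the least $m$ such that $M$ has an exhausting Morse function whose critical points all have index at most $m$. Every open manifold has $\hd(M)\leq n-1$ \cite{P}. A metric is \emph{non-collapsed} if $\inf_{p}\vol\,B(p,1)>0$. For an open manifold put
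\[
\Lambda(M)=\sup\left\{ \lambda_{1}(M,g):g\text{ complete, non-collapsed, }\ric_{g}\geq-(n-1)\right\} .
\]
Our main result computes this invariant. The topology of $M$ is allowed to be infinite.

\begin{thm}
\label{main}For every open manifold $M^{n}$,
\[
\Lambda(M)=\begin{cases}
\dfrac{(n-1)^{2}}{4} & \text{if }\hd(M)\leq n-2,\\[2mm]
n-2 & \text{if }\hd(M)=n-1.
\end{cases}
\]
\end{thm}

The two values differ when $n\geq4$. In that case, if $M$ has one metric in this class with $\lambda_{1}>n-2$, then it has metrics with $\lambda_{1}$ arbitrarily close to Cheng's bound.

Theorem \ref{main} has two halves. The first is an obstruction.

\begin{thm}
\label{obstruction}If a complete non-collapsed manifold $M^{n}$ has $\ric\geq-(n-1)$ and $\lambda_{1}>n-2$, then $\hd(M)\leq n-2$.
\end{thm}

This conclusion cannot be obtained by counting the ends of $M$ and of its coverings. For example, it excludes the product of the Whitehead manifold with $S^{n-3}$, $n\geq5$, which is simply connected and has one end (Remark \ref{semistable}).

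The second half shows that there is no other obstruction. Let $h$ be the Cheeger constant, that is, the infimum of $\mathrm{area}(\partial\Omega)/\vol(\Omega)$ over smooth compact domains $\Omega$.

\begin{thm}
\label{existence}Let $M^{n}$ be an open manifold and let $\epsilon>0$. Then $M$ has a complete non-collapsed metric of bounded curvature with
\[
\ric\geq-(n-1),\qquad\lambda_{1}>n-2-\epsilon.
\]
If $\hd(M)\leq n-2$, the metric can be chosen so that moreover
\[
h>n-1-\epsilon,\qquad\lambda_{1}>\frac{(n-1)^{2}}{4}-\epsilon.
\]
\end{thm}

The second statement applies to every vector bundle of rank at least two over a closed manifold, and to every Stein manifold of complex dimension at least two. By attaching $1$-handles and $2$-handles one also gets examples with any countable fundamental group, in each dimension $n\geq4$.

For manifolds of finite topological type the condition on handles becomes a condition on fundamental groups, and the non-collapsing assumption can be weakened. This gives a converse to the theorems of Li-Wang and Vieira.

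\begin{thm}
\label{finite}Let $M$ be the interior of a compact manifold $X^{n}$ with non-empty boundary, $n\geq5$, and fix $\frac{4}{n-1}<a<\frac{n}{n-1}$. The following are equivalent.
\begin{enumerate}
\item $\partial X$ is connected and $\pi_{1}(\partial X)\to\pi_{1}(X)$ is onto.
\item For every $\epsilon>0$ and every conformal class on $\partial X$ there is a conformally compact metric with this conformal infinity, $\ric\geq-(n-1)$ and $\lambda_{1}>\frac{(n-1)^{2}}{4}-\epsilon$.
\item $M$ has a complete metric with $\ric\geq-(n-1)$ and $\lambda_{1}>n-2$, all of whose ends have infinite volume.
\item $M$ has a complete metric satisfying (\ref{eq:wpi}) and $\ric\geq-aq$ for some $q$, all of whose ends are non-parabolic.
\end{enumerate}
\end{thm}

For example, a closed manifold of dimension $n\geq5$ with a point removed has $\Lambda=(n-1)^{2}/4$ if it is simply connected, and $\Lambda=n-2$ otherwise.

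The construction also applies to closed manifolds. Antonelli and Xu proved that a closed manifold satisfying (\ref{eq:wpi}) and $\ric>-aq$ with $0<a\leq\frac{n-1}{n-2}$ has finite fundamental group \cite{AX1}. They also proved that for larger $a$ the condition is preserved by connected sums \cite{AX2}. We show that for larger $a$ it imposes no restriction at all.

\begin{thm}
\label{closed}Let $n\geq5$ and $a>\frac{n-1}{n-2}$. Every closed manifold $M^{n}$ has a metric and a smooth function $q$ satisfying (\ref{eq:wpi}) and $\ric>-aq$.
\end{thm}

The closest analogue of Theorem \ref{main} concerns compact manifolds with positive Ricci curvature and mean convex boundary. There the obstruction goes back to Sha \cite{S} and Wu \cite{Wu}, and the construction is due to Lawson and Michelsohn \cite{LM}. Antonelli, Li and Sweeney recently derived condition (1) of Theorem \ref{finite} for manifolds with mean convex boundary under a spectral Ricci bound \cite{ALS}. Like them, we use geodesics of a conformal metric, an idea of Shen and Ye \cite{SY}. To prove Theorem \ref{obstruction} we apply Wylie's weighted Riccati inequality \cite{Wy} to the distance to infinity in that metric, and then use Wu's smoothing theorem.

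The proof of Theorem \ref{existence} attaches handles at conformal infinity. Boundary connected sums of conformally compact Einstein manifolds were constructed by Mazzeo and Pacard \cite{MP}. Necks along which the curvature of a hyperbolic factor varies slowly appear in the work of Ammann, Dahl and Humbert on the Yamabe invariant \cite{ADH}. The main new ingredient here is an explicit family of model handles of every index less than $n$ (Lemma \ref{models}). In codimension two these are the Kottler Einstein metrics \cite{B}, and the vector field that controls their spectrum is suggested by Lee's argument in \cite{Lee}.

By Li and Wang's theorem, the supremum in the second case of Theorem \ref{main} is in general not attained. We do not determine when it is attained in the first case.

\section{Elimination of handles of index $n-1$}

A smooth function is \emph{strictly $(n-1)$-convex} if its Hessian has positive trace on every tangent hyperplane. A \emph{lower support function} for $F$ at $p$ is a smooth function, defined near $p$, which is at most $F$ and equals $F$ at $p$. We use the following case of Wu's smoothing theorem. The metric need not be complete.

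\begin{lem}[Wu \cite{Wu}]
\label{wu}Let $F$ be a locally Lipschitz function on a Riemannian manifold. Suppose that for every compact set $K$ there are $c,C>0$ with the following property: at each $p\in K$ the function $F$ has a lower support function whose Hessian at $p$ is at least $-C$ and has trace at least $c$ on every hyperplane. Then there is a smooth strictly $(n-1)$-convex function $\widetilde{F}$ with $|\widetilde{F}-F|<1$.
\end{lem}

The hypothesis places $F$ in Wu's class $C(n-1)$, because the lower bound on the Hessian makes the trace inequality persist for almost orthonormal frames.

In this section $\gamma=\frac{n-1}{n-2}$. A curve is \emph{divergent} if it eventually leaves every compact set. Theorem \ref{obstruction} will follow from the next lemma, which needs no constant lower bound on the Ricci curvature.

\begin{lem}
\label{convex}Let $(M^{n},g)$ be complete and open, and let $u$ be a bounded positive smooth function with
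\[
\ric>\gamma\frac{\Delta u}{u}\,g.
\]
Let $\rho(p)$ be the infimum of the lengths, in the metric $\hat{g}=u^{2\gamma}g$, of divergent curves starting at $p$. If $\rho$ is finite and tends to zero at infinity, then $\hd(M)\leq n-2$.
\end{lem}

\begin{proof}
Put $w=\log u$ and $\psi=(n-1)w$. The formulas for a conformal change give
\begin{align}
T & :=\widehat{\ric}+\hat{\nabla}^{2}\psi+\frac{d\psi\otimes d\psi}{n-1}\nonumber \\
 & =\ric-\gamma\frac{\Delta u}{u}g+\gamma\left(|\nabla w|^{2}g-dw\otimes dw\right)>0.\label{eq:T}
\end{align}
The function $\rho$ is positive and $1$-Lipschitz for $\hat{g}$, and the sets $\{\rho\geq c\}$ with $c>0$ are compact.

\emph{Step 1: support functions.} For each $p$ there is a unit speed $\hat{g}$-geodesic $\sigma:[0,\rho(p))\to M$ starting at $p$ with
\begin{equation}
\rho(\sigma(t))=\rho(p)-t.\label{eq:ray}
\end{equation}
Indeed, the minimum of $\rho$ on a geodesic sphere of small radius $\delta$ about $p$ is $\rho(p)-\delta$. Let $\sigma$ be the geodesic through a minimum point. If (\ref{eq:ray}) holds on $[0,t_{0})$ with $t_{0}<\rho(p)$, then $\sigma$ stays in a compact set and so extends to $t_{0}$. Repeat the construction at $\sigma(t_{0})$. The resulting broken geodesic is minimizing, since $\rho$ drops by its length, so it has no corner. This proves (\ref{eq:ray}).

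The geodesic $\sigma$ is minimizing. It is divergent because $\rho\to0$ along it, and hence it has infinite $g$-length.

Fix $t<\rho(p)$. Since $\sigma$ minimizes beyond $t$, no point of $\sigma([0,t))$ is conjugate to $\sigma(t)$. The exponential map at $\sigma(t)$ therefore defines a smooth radial distance function $r$ near $\sigma([0,t))$, and $r$ is at least the $\hat{g}$-distance to $\sigma(t)$. Thus
\[
\beta=-\rho(\sigma(t))-r
\]
is a lower support function for $-\rho$ at $p$.

\emph{Step 2: the tangential trace.} Along $\sigma$ let a prime denote $\partial_{r}$, and put $\mu=\hat{\Delta}r-\psi'$ and $Q=u^{2}\mu$. The Riccati inequality gives
\[
\mu'\leq-\frac{(\mu+\psi')^{2}}{n-1}-\widehat{\ric}(\partial_{r},\partial_{r})-\psi''=-\frac{\mu^{2}+2\mu\psi'}{n-1}-T(\partial_{r},\partial_{r}).
\]
Equivalently,
\begin{equation}
Q'\leq-\frac{Q^{2}}{(n-1)u^{2}}-u^{2}T(\partial_{r},\partial_{r}).\label{eq:riccati}
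\end{equation}
Let $p$ range over a compact set $K$, and put $\delta=\frac{1}{2}\min_{K}\rho$. By (\ref{eq:T}) the function $Q$ is decreasing in $r$. If it is positive at $\sigma(\delta)$, then integrating $(1/Q)'$ shows that
\[
Q(\sigma(\delta))\leq(n-1)\left(\int_{\delta}^{t}u(\sigma(\tau))^{-2}d\tau\right)^{-1},
\]
and otherwise this bound is trivial. The integral equals the integral of $u^{\gamma-2}$ with respect to $g$-arclength. It tends to infinity as $t\to\rho(p)$, because $\gamma\leq2$ and $u$ is bounded.

The segment $\sigma([0,\delta])$ lies in the compact set $\{\rho\geq\delta\}$. By (\ref{eq:riccati}), $Q$ decreases along it by at least some constant $2c>0$ depending only on $K$. Taking $t$ close to $\rho(p)$, we obtain $Q(p)\leq-c$. The curvature of $\hat{g}$ is bounded on $\{\rho\geq\delta\}$, so Hessian comparison along the same segment bounds $\hat{\nabla}^{2}r$ at $p$ from above by a constant depending only on $K$.

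Now use the metric $\check{g}=u^{-2}\hat{g}$. We have
\[
\check{\nabla}^{2}r=\hat{\nabla}^{2}r+dw\otimes dr+dr\otimes dw-w'\hat{g},
\]
so the $\check{g}$-trace of $\check{\nabla}^{2}r$ on $\ker dr$ is $Q$. Let $B=\check{\nabla}^{2}\beta(p)$ and let $\nu$ be a $\check{g}$-unit normal to $\ker dr$. Since $\hat{\nabla}^{2}r(\nu,\cdot)=0$, we have, with respect to $\check{g}$,
\[
\tr_{\nu^{\perp}}B\geq c,\qquad B\geq-C,\qquad|B(\nu,\cdot)|\leq C,\qquad|d\beta|=u,
\]
where $c$ and $C$ depend only on $K$.

\emph{Step 3: all hyperplanes.} Write a unit vector as $e=\cos\theta\,\nu+\sin\theta\,v$, with $v$ a unit vector orthogonal to $\nu$. Using $B(v,v)\leq\tr_{\nu^{\perp}}B+(n-2)C$, we get
\[
\tr_{e^{\perp}}B=\tr_{\nu^{\perp}}B+B(\nu,\nu)-B(e,e)\geq c\cos^{2}\theta-(n+1)C|\sin\theta|.
\]
For a smooth convex function $\chi$ on $(-\infty,0)$ with $\chi'>0$, it follows that
\[
\tr_{e^{\perp}}\check{\nabla}^{2}(\chi\circ\beta)\geq\chi'\left(c\cos^{2}\theta-(n+1)C|\sin\theta|+\frac{\chi''}{\chi'}u^{2}\sin^{2}\theta\right).
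\]
The bracket is at least $c/2$ once $\chi''/\chi'$ exceeds a constant depending on $K$. Apply this to the compact sets $\{2^{-i-1}\leq\rho\leq2^{-i}\}$, $i\in\mathbb{Z}$. We can choose one $\chi$ that meets all the resulting conditions and tends to infinity at $0$. Then $F=\chi(-\rho)$ is exhausting and satisfies the hypothesis of Lemma \ref{wu} for $\check{g}$.

We obtain a smooth exhausting strictly $(n-1)$-convex function. After a small perturbation in the strong $C^{2}$ topology it is also a Morse function. Its Hessian is not negative definite on any hyperplane, so every critical point has index at most $n-2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{obstruction}]
Since $\lambda_{1}>0$, the manifold is open. Fix $n-2<\lambda<\lambda_{1}$ and a non-zero function $\phi\geq0$ in $C_{c}^{\infty}(M)$. The function
\[
u=(-\Delta-\lambda)^{-1}\phi=\int_{0}^{\infty}e^{\lambda t}e^{t\Delta}\phi\,dt
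\]
is smooth, positive and in $L^{2}$, and $\Delta u\leq-\lambda u$. Hence
\[
\gamma\frac{\Delta u}{u}\leq-\gamma\lambda<-(n-1)\leq\ric.
\]
Outside a compact set $\Delta u=-\lambda u$, so the Cheng-Yau gradient estimate \cite{CY} gives $|\nabla\log u|\leq C$ on $M$. Therefore
\[
u(p)^{2}\,\vol\,B(p,1)\leq e^{2C}\int_{B(p,1)}u^{2}.
\]
As $M$ is non-collapsed, $u$ tends to zero at infinity.

Let $d$ be the distance from a point $p$. By Laplacian comparison, $\Delta d^{2}\leq4n$ on $B(p,1)$ in the barrier sense. Also $\Delta(-\log u)\geq\lambda$. So for $c=\lambda/(8n)$ the maximum of $-\log u-cd^{2}$ on the closed unit ball is attained at a point $p'$ with $d(p')=1$, and then $u(p')\leq e^{-c}u(p)$.

Iterating, we get a curve from $p$ made of unit segments, with $u\leq e^{C-ci}u(p)$ on the $i$-th segment. The curve is divergent because $u\to0$ along it. Its $\hat{g}$-length is at most a constant times $u(p)^{\gamma}$. Thus $\rho$ is finite and tends to zero at infinity, and Lemma \ref{convex} applies.
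\end{proof}

\begin{rem}
\label{semistable}Let $F$ be an exhausting Morse function with indices at most $n-2$, and let $b<b'$ be regular values. Then $\{F\geq b\}$ is obtained from $\{F\geq b'\}$ by attaching handles of index at least two. So all these sets are connected, and the inclusions are onto on $\pi_{1}$. In other words, $M$ has one end and is semistable at infinity. The Whitehead manifold is not semistable at infinity (see \cite{G}), and neither is its product with $S^{n-3}$ for $n\geq5$. By Theorem \ref{main} this product has $\Lambda=n-2$.
\end{rem}

\section{Construction of metrics with large spectrum}

We construct a metric together with a vector field. For any smooth vector field $Z$, expanding $\int|\nabla\phi+\phi Z|^{2}\geq0$ gives the weighted Poincar\'e inequality
\begin{equation}
\int_{M}\left(\dv Z-|Z|^{2}\right)\phi^{2}\leq\int_{M}|\nabla\phi|^{2},\qquad\phi\in C_{c}^{\infty}(M).\label{eq:field}
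\end{equation}
A \emph{pair} $(g,Y)$ consists of a metric and a vector field. The \emph{hyperbolic pair} is
\[
g=x^{-2}\left(dx^{2}+|d\xi|^{2}\right),\qquad Y=-x\partial_{x},\qquad x>0,\ \xi\in\R^{n-1}.
\]

We first define the model handles. Let $1\leq j\leq n-1$, $k=n-j$ and $0\leq\kappa\leq1$. Put
\[
\alpha=\frac{2(j-1)}{k}\quad\text{if }k\geq2,\qquad\alpha=0\quad\text{if }k=1.
\]
For $y\in\R^{k}$ put $r=\sqrt{1+|y|^{2}}$, and define
\begin{equation}
W(r)=r^{2}-1+(1-\kappa^{2})(1-r^{-\alpha}),\qquad b_{\kappa}=\frac{W'(1)}{2},\label{eq:W}
\end{equation}
\begin{equation}
g_{\kappa}=\frac{dr^{2}}{W}+\frac{W}{b_{\kappa}^{2}}\,g_{S^{k-1}}.\label{eq:fiber}
\end{equation}
For $k=1$ this means $g_{\kappa}=dy^{2}/(1+y^{2})$.

We can write $W=|y|^{2}\omega(r)$, with $\omega$ smooth and positive and $\omega(1)=b_{\kappa}$. The coefficients of $d|y|^{2}$ and $|y|^{2}g_{S^{k-1}}$ in (\ref{eq:fiber}) are then $1/(r^{2}\omega)$ and $\omega/b_{\kappa}^{2}$. They are smooth functions of $|y|^{2}$ and they agree at the origin. Hence $g_{\kappa}$ is a smooth complete metric on $\R^{k}$, depending smoothly on $\kappa$.

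The \emph{models of index $j$} are the following pairs on $\R^{k}\times\R\times\R^{j-1}$:
\begin{equation}
g=g_{\kappa}+r^{2}\left(ds^{2}+e^{2\kappa s}|d\xi|^{2}\right),\qquad Y=\nabla(\log r+\kappa s)=\frac{W}{r}\partial_{r}+\frac{\kappa}{r^{2}}\partial_{s}.\label{eq:model}
\end{equation}
The \emph{model of index $0$} is hyperbolic space with $Y=\nabla\log\cosh d$, where $d$ is the distance from a point.

For $\kappa=1$ the model (\ref{eq:model}) is the hyperbolic pair. To see this, take $x>0$ and $z\in\R^{k}$, and put $y=z/x$ and $e^{-s}=\sqrt{x^{2}+|z|^{2}}$. Then $1/x=re^{s}$, and for any Riemannian manifold $(N,g_{N})$,
\begin{equation}
\frac{dx^{2}+|dz|^{2}+g_{N}}{x^{2}}=g_{1}+r^{2}\left(ds^{2}+e^{2s}g_{N}\right),\qquad-x\partial_{x}=\nabla(\log r+s).\label{eq:polar}
\end{equation}
For $\kappa=0$ the model is invariant under all Euclidean motions of the factor $\R^{j}$. This will allow us to close up the core of a handle.

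\begin{lem}
\label{models}Every model satisfies
\[
\ric\geq-(n-1),\qquad|Y|\leq1,\qquad\dv Y\geq1+(n-2)|Y|^{2}.
\]
The models of index at most $n-2$ satisfy $\dv Y\geq n-1$. The curvature of the models is bounded, and the volume of their unit balls is bounded below, by positive constants depending only on $n$.
\end{lem}

\begin{proof}
For index $0$ we have $|Y|=\tanh d$ and $\dv Y=n-1+\cosh^{-2}d$.

Let $j\geq1$. The metric is a doubly warped product, and $ds^{2}+e^{2\kappa s}|d\xi|^{2}$ has constant curvature $-\kappa^{2}$. So the Ricci tensor is diagonal. Its eigenvalues along $\partial_{r}$, along $\R^{j}$ and along $S^{k-1}$ (if $k\geq2$) are
\begin{align*}
R_{1} & =-j\frac{W'}{2r}-(k-1)\frac{W''}{2},\\
R_{2} & =-k\frac{W'}{2r}-(j-1)\frac{W+\kappa^{2}}{r^{2}},\\
R_{3} & =-\frac{W''}{2}-j\frac{W'}{2r}+(k-2)\frac{b_{\kappa}^{2}-(W'/2)^{2}}{W}.
\end{align*}
Put $E=(1-\kappa^{2})r^{-\alpha-2}$. Then
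\[
|Y|^{2}=\frac{W+\kappa^{2}}{r^{2}}=1-E,\qquad\frac{W'}{2r}=1+\frac{\alpha}{2}E,\qquad\frac{W''}{2}=1-\frac{\alpha(\alpha+1)}{2}E.
\]
Also $\Delta\log r=kW'/(2r)+(j-1)W/r^{2}$ and $\Delta s=(j-1)\kappa/r^{2}$, so
\[
\dv Y=-R_{2}.
\]

If $k=1$ then $\alpha=0$, $R_{1}=-(n-1)$ and $R_{2}=-(n-1)+(n-2)E$. Hence $\dv Y=1+(n-2)|Y|^{2}$.

If $k\geq2$ then $j=1+k\alpha/2$, and substitution gives
\begin{align*}
R_{1}+(n-1) & =(k-2)\frac{\alpha(\alpha+2)}{4}E,\\
R_{2}+(n-1) & =0,\\
R_{3}+(n-1) & =(k-2)\frac{G}{W},\qquad G=W+b_{\kappa}^{2}-\frac{(W')^{2}}{4}-\frac{\alpha^{2}}{4}EW.
\end{align*}
We have $G(1)=0$. Since $W'>0$ and $E'\leq0$,
\[
G'=\frac{\alpha(\alpha+2)}{4}EW'-\frac{\alpha^{2}}{4}E'W\geq0.
\]
Thus $\ric\geq-(n-1)$ and $\dv Y=n-1\geq1+(n-2)|Y|^{2}$.

Finally, the isometry group of (\ref{eq:model}) is transitive on the level sets of $r$. As $r\to\infty$, the pointed models converge smoothly to hyperbolic space, uniformly in $\kappa$. The last assertion follows by compactness.
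\end{proof}

From now on $\epsilon>0$ is small in terms of $n$, and $m$ is $n-2$ or $n-1$. A pair $(g,Y)$ is \emph{$(\epsilon,m)$-modelled at $p$} if there are a model $(g_{*},Y_{*})$ of index at most $m$ and an embedding $\Phi$ of a closed unit ball of the model, taking the center to $p$, such that
\[
\|\Phi^{*}g-g_{*}\|_{C^{2}(g_{*})}+\|\Phi^{*}Y-Y_{*}\|_{C^{1}(g_{*})}<\epsilon.
\]
The image of $\Phi$ lies in $B(p,2)$.

Let $X$ be a compact manifold with boundary, possibly disconnected, and let $x$ be a defining function of $\partial X$. A pair on the interior of $X$ is \emph{asymptotically hyperbolic} if $\bar{g}=x^{2}g$ extends to a smooth metric on $X$, $|dx|_{\bar{g}}=1$ on $\partial X$, and
\[
Y=-x\bar{\nabla}x+x^{2}V
\]
with $V$ smooth on $X$. This does not depend on the choice of $x$. An \emph{$(\epsilon,m)$-pair on $X$} is an asymptotically hyperbolic pair that is $(\epsilon,m)$-modelled at every point. For example, the model of index $0$ is an $(\epsilon,m)$-pair on the closed ball.

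The next lemma shows that the conformal infinity can be changed at will.

\begin{lem}
\label{infinity}Let $(g,Y)$ be an $(\epsilon,m)$-pair on $X$. Fix a collar $[0,1)\times\partial X$ with first coordinate $x$, a metric $g_{\partial}$ on $\partial X$, and a compact set $K$ in the interior of $X$. There is an $(\epsilon,m)$-pair that equals $(g,Y)$ near $K$ and equals
\[
(g',Y')=\left(x^{-2}(dx^{2}+g_{\partial}),\,-x\partial_{x}\right)
\]
near $\partial X$.
\end{lem}

\begin{proof}
For $\theta\in[0,1]$ define a pair on the collar by
\[
(g^{\theta})^{-1}=(1-\theta)g^{-1}+\theta(g')^{-1},\qquad Y^{\theta}=(1-\theta)Y+\theta Y'.
\]
Both $|dx|_{\bar{g}}^{2}$ and $\bar{\nabla}x$ are linear in the inverse metric, so each of these pairs is asymptotically hyperbolic.

Fix a smooth function $\eta:\R\to[0,1]$ with $\eta=1$ on $(-\infty,1]$ and $\eta=0$ on $[2,\infty)$. For small $\delta>0$ let $\theta$ be the function $1-\eta(\delta\log(1/x))$. The resulting pair equals $(g,Y)$ where $x\geq e^{-1/\delta}$ and equals $(g',Y')$ where $x\leq e^{-2/\delta}$.

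Suppose that for a sequence $\delta_{i}\to0$ it fails to be $(\epsilon,m)$-modelled at points $p_{i}$. The original chart $\Phi$ at $p_{i}$ must meet the modified region, so $x(p_{i})\to0$. After passing to a subsequence, $p_{i}\to p_{\infty}\in\partial X$ and $\theta(p_{i})\to\theta_{\infty}$. Center boundary coordinates at the projection of $p_{i}$ to $\partial X$, and dilate all coordinates by $1/x(p_{i})$. On compact subsets of the open half-space, $\theta$ converges smoothly to the constant $\theta_{\infty}$. So the pairs converge smoothly to $(x^{-2}\bar{g}_{\infty},-x\bar{\nabla}x)$, where $\bar{g}_{\infty}=\bar{g}^{\theta_{\infty}}(p_{\infty})$ has constant coefficients and $|dx|_{\bar{g}_{\infty}}=1$. After a linear change of coordinates preserving $x$, this is the hyperbolic pair. This is a contradiction.
\end{proof}

The main step is the attachment of one handle.

\begin{lem}
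\label{handle}Let $(g,Y)$ be an $(\epsilon,m)$-pair on $X$, and let $X^{-}$ be the complement of an open collar of $\partial X$. Let $X'$ be obtained from $X$ by attaching a handle of index $j\leq m$. Then $X'$ has an $(\epsilon,m)$-pair that equals $(g,Y)$ near $X^{-}$.
\end{lem}

\begin{proof}
If $j=0$, add a disjoint copy of the model of index $0$. Let $j\geq1$, and let $S^{j-1}\times D^{k}\subset\partial X$ be the attaching region. By Lemma \ref{infinity} we may assume that near the attaching sphere
\[
g=x^{-2}\left(dx^{2}+|dz|^{2}+g_{S^{j-1}}\right),\qquad Y=-x\partial_{x},\qquad z\in D^{k}.
\]
Take $s_{0}$ large. By (\ref{eq:polar}), the region $\{x>0,\ x^{2}+|z|^{2}<e^{-2s_{0}}\}$, which is disjoint from $X^{-}$, is $\R^{k}\times(s_{0},\infty)\times S^{j-1}$ with
\begin{equation}
g=g_{1}+r^{2}\left(ds^{2}+e^{2s}g_{S^{j-1}}\right),\qquad Y=\frac{r^{2}-1}{r}\partial_{r}+\frac{1}{r^{2}}\partial_{s}.\label{eq:old}
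\end{equation}

\emph{Step 1: the core.} Let $\eta$ be as in the previous proof. For small $\delta>0$ put
\[
\kappa(s)=\eta(\delta s),\qquad f(s)=\exp\int_{0}^{s}\kappa.
\]
Then $f=e^{s}$ for $s\leq1/\delta$, and $f$ is a constant $f_{\infty}\geq e^{1/\delta}$ for $s\geq2/\delta$. Fix a metric $g_{D}$ on $D^{j}$ that near the boundary is the product of an interval and the unit sphere. Give $(s_{0},3/\delta]\times S^{j-1}$ the metric $ds^{2}+f^{2}g_{S^{j-1}}$, and attach $(D^{j},f_{\infty}^{2}g_{D})$ at $s=3/\delta$. Call the resulting open disc $(L,g_{L})$. Extend $\kappa$ and $\kappa\partial_{s}$ by zero over $D^{j}$.

\emph{Step 2: the handle.} On $\R^{k}\times L$ put
\[
W^{\delta}=r^{2}-1+\eta(\delta r)(1-\kappa^{2})(1-r^{-\alpha}),
\]
\begin{equation}
g^{\delta}=\frac{dr^{2}}{W^{\delta}}+\frac{W^{\delta}}{b_{\kappa}^{2}}g_{S^{k-1}}+r^{2}g_{L},\qquad Y^{\delta}=\frac{W^{\delta}}{r}\partial_{r}+\frac{\kappa}{r^{2}}\partial_{s},\label{eq:new}
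\end{equation}
where $\kappa$ is now a function on $L$. This pair is smooth, since for $r\leq1/\delta$ the metric on the first factor is $g_{\kappa}$. It agrees with (\ref{eq:old}) for $s\leq1/\delta$, so we may use it to replace (\ref{eq:old}).

Compactify $\R^{k}$ to a closed hemisphere, with defining function $\bar{x}=1/r$. The replacement removes a half-disc neighborhood of the attaching sphere and glues in $D^{k}\times D^{j}$ along its bundle of hemispheres, with the given framing. The result is $X'$. Near the boundary of the hemisphere,
\[
\bar{x}^{2}g^{\delta}=\frac{d\bar{x}^{2}}{1-\bar{x}^{2}}+\frac{1-\bar{x}^{2}}{b_{\kappa}^{2}}g_{S^{k-1}}+g_{L},\qquad Y^{\delta}=-(1-\bar{x}^{2})\bar{x}\partial_{\bar{x}}+\bar{x}^{2}\kappa\partial_{s}.
\]
So the new pair is asymptotically hyperbolic on $X'$.

\emph{Step 3: comparison with the models.} Suppose that for a sequence $\delta_{i}\to0$ the new pair fails to be $(\epsilon,m)$-modelled at points $p_{i}$. In (\ref{eq:old}) we have $|\nabla s|\leq1$, so the original charts remain valid at all points outside $\{s\geq1/\delta_{i}-2\}$. Hence $p_{i}=(y_{i},l_{i})\in\R^{k}\times L$, where $s(l_{i})\geq1/\delta_{i}-2$ or $l_{i}\in D^{j}$. Pass to a subsequence with $\kappa(l_{i})\to\kappa_{\infty}$.

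On balls of any fixed radius about $l_{i}$, the function $\kappa$ converges smoothly to $\kappa_{\infty}$. The radii $f$ of the spheres and the scale $f_{\infty}$ of the disc tend to infinity, and $f'/f=\kappa$. Therefore $(L,g_{L},l_{i})$ converges smoothly to $\R^{j}$ with the metric $ds^{2}+e^{2\kappa_{\infty}s}|d\xi|^{2}$, and $\kappa\partial_{s}$ converges to $\kappa_{\infty}\partial_{s}$. This includes the case $l_{i}\in D^{j}$, where $\kappa_{\infty}=0$.

If a subsequence of $y_{i}$ is bounded, then the pairs (\ref{eq:new}) based at $p_{i}$ subconverge smoothly to the model of index $j$ with parameter $\kappa_{\infty}$.

Otherwise $r_{i}=r(y_{i})\to\infty$. Use the coordinate $r/r_{i}$, together with normal coordinates for $r_{i}^{2}(b_{\kappa_{\infty}}^{-2}g_{S^{k-1}}+g_{L})$. The function $W^{\delta}-r^{2}$ is bounded uniformly in $\delta$, and so are its derivatives with respect to $r\partial_{r}$ and along $L$. The field $\kappa r^{-2}\partial_{s}$ tends smoothly to zero in these coordinates. So the pairs converge smoothly to $(r^{-2}dr^{2}+r^{2}|d\xi|^{2},\,r\partial_{r})$ with $\xi\in\R^{n-1}$, which is the hyperbolic pair.

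Both cases contradict the choice of $p_{i}$. Hence the new pair is an $(\epsilon,m)$-pair for small $\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{existence}]
Let $m=n-2$ if $\hd(M)\leq n-2$, and $m=n-1$ otherwise. Take an exhausting Morse function with indices at most $m$ and distinct critical values. It gives compact sublevel sets $M_{0}\subset M_{1}\subset\cdots$, where $M_{0}$ is a ball and $M_{i+1}$ is obtained from $M_{i}$ by adding a collar and one handle.

We construct compact manifolds $X_{i}$ with $(\epsilon,m)$-pairs, complements $X_{i}^{-}\subset X_{i}$ of open collars, and diffeomorphisms $M_{i}\to X_{i}^{-}$. Start with the model of index $0$. Given $X_{i}$, transport the next attaching map to $\partial X_{i}$ through the collar, and apply Lemma \ref{handle} to get $X_{i+1}$. The diffeomorphism $M_{i}\to X_{i}^{-}$ extends to a diffeomorphism $M_{i+1}\to X_{i+1}$. Choose $X_{i+1}^{-}$ so that it contains the $3$-neighborhood of $X_{i}^{-}$. Then compose with a diffeomorphism $X_{i+1}\to X_{i+1}^{-}$ that shrinks the collar and fixes $X_{i}^{-}$.

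If there are finitely many critical points, then $M$ is diffeomorphic to the interior of the last $X_{i}$. Otherwise $M$ is diffeomorphic to the increasing union of the $X_{i}^{-}$, and this union is complete by the choice of $X_{i+1}^{-}$. In both cases $M$ carries a complete pair $(g,Y)$ that is $(\epsilon,m)$-modelled at every point.

By Lemma \ref{models} and volume comparison, $g$ has bounded curvature and is non-collapsed. Moreover, with constants $C$ depending only on $n$,
\begin{equation}
\ric\geq-(n-1)-C\epsilon,\qquad|Y|\leq1+C\epsilon,\qquad\dv Y\geq1+(n-2)|Y|^{2}-C\epsilon.\label{eq:almost}
\end{equation}
Taking $Z=(n-2)Y$ in (\ref{eq:field}) gives $\lambda_{1}\geq n-2-C\epsilon$.

If $m=n-2$, we also have $\dv Y\geq n-1-C\epsilon$. The divergence theorem then gives $h\geq n-1-C\epsilon$. Taking $Z=\frac{n-1}{2}Y$ in (\ref{eq:field}) gives $\lambda_{1}\geq(n-1)^{2}/4-C\epsilon$.

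Multiplying $g$ by $1+C\epsilon$ achieves $\ric\geq-(n-1)$ and changes these bounds by $O(\epsilon)$. Since $\epsilon$ can be taken arbitrarily small, the theorem follows.
\end{proof}

\begin{rem}
\label{compact}Suppose a compact manifold $X$ is built from handles of index at most $m$. Then the construction takes finitely many steps and gives a conformally compact metric on the interior of $X$. A last application of Lemma \ref{infinity}, before rescaling, prescribes the conformal infinity.
\end{rem}

\begin{proof}[Proof of Theorem \ref{main}]
The lower bounds are given by Theorem \ref{existence}. The upper bounds are given by Cheng's inequality and Theorem \ref{obstruction}.
\end{proof}

\section{Applications to weighted Poincar\'e inequalities}

We begin with the constant weight $q=\lambda_{1}$.

\begin{cor}
Let $M^{n}$ be open and let $a>0$. Consider complete non-collapsed metrics on $M$ with $\lambda_{1}>0$ and $\ric\geq-a\lambda_{1}$.
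\begin{enumerate}
\item If $a<\frac{4}{n-1}$, there is no such metric.
\item If $\frac{4}{n-1}<a<\frac{n-1}{n-2}$, there is one if and only if $\hd(M)\leq n-2$.
\item If $a>\frac{n-1}{n-2}$, there is always one.
\end{enumerate}
\end{cor}

\begin{proof}
By volume comparison, non-collapsing is preserved by scaling. So such a metric exists if and only if there is a complete non-collapsed metric with $\ric\geq-(n-1)$ and $\lambda_{1}\geq(n-1)/a$. Now apply Theorem \ref{main}.
\end{proof}

Next we treat arbitrary weights on manifolds of finite topological type.

\begin{proof}[Proof of Theorem \ref{finite}]
Assume (1), so that the pair $(X,\partial X)$ is $1$-connected. Since $n\geq5$, the manifold $X$ can be built on a collar of $\partial X$ without handles of index $0$ or $1$ \cite{Wall}. The dual decomposition builds $X$ from handles of index at most $n-2$. Remark \ref{compact} gives (2).

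Assume (2) and take $\epsilon$ small. The ends have infinite volume, and $(n-1)^{2}/4>n-2$, so (3) holds. Since $\lambda_{1}>0$, ends of infinite volume are non-parabolic \cite{LW2001}. Also $a\lambda_{1}>n-1$, so (4) holds with $q=\lambda_{1}$.

It remains to show that (3) and (4) fail when (1) fails. Let $\Sigma$ be a component of $\partial X$, and let $\widetilde{X}$ be the covering associated with the image of $\pi_{1}(\Sigma)$ in $\pi_{1}(X)$. Then $\partial\widetilde{X}$ contains a copy of $\Sigma$. Because (1) fails, it has at least one other component. A compact hypersurface parallel to the copy of $\Sigma$ divides the interior $\widetilde{M}$ of $\widetilde{X}$ into two ends. The first is a copy of an end of $M$. The second contains a covering of an end $U$ of $M$.

Inequality (\ref{eq:wpi}) is equivalent to the existence of a positive solution of $\Delta v+qv=0$ \cite{FCS}, so it passes to coverings. In particular $\lambda_{1}(\widetilde{M})\geq\lambda_{1}(M)$. For a metric as in (3), both ends of $\widetilde{M}$ have infinite volume. This contradicts Li and Wang's theorem.

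For a metric as in (4), the first end is non-parabolic. The end $U$ carries a harmonic function that equals $1$ on $\partial U$ and takes values in $(0,1)$ inside. Lift it and extend it by $1$. This gives a positive superharmonic function on the second end, equal to $1$ near its boundary and less than $1$ somewhere. So the second end is also non-parabolic. By \cite{LT}, $\widetilde{M}$ has a non-zero $L^{2}$ harmonic one-form. This contradicts Vieira's theorem.
\end{proof}

For closed manifolds we puncture, apply the construction, and close up the end.

\begin{proof}[Proof of Theorem \ref{closed}]
By (\ref{eq:field}) it suffices to find a metric and a vector field $Z$ with
\begin{equation}
\ric+a\left(\dv Z-|Z|^{2}\right)>0.\label{eq:goal}
\end{equation}
Let $X$ be the complement of an open ball in $M$. It is built from handles of index at most $n-1$. By Lemmas \ref{handle} and \ref{infinity} it has an $(\epsilon,n-1)$-pair that near the boundary is
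\[
g=dt^{2}+e^{2t}g_{S^{n-1}},\qquad Y=\partial_{t}.
\]
Here $S^{n-1}$ is identified with the boundary of the removed ball. Since $a(n-2)>n-1$, it follows from (\ref{eq:almost}) that $Z=(n-2)Y$ satisfies (\ref{eq:goal}) when $\epsilon$ is small.

We modify the end within the family
\[
g=dt^{2}+b(t)^{2}g_{S^{n-1}},\qquad Z=\frac{\sigma}{\ell}\partial_{t},\qquad\ell=\frac{b}{b'},\qquad\tau=\ell'.
\]
We may prescribe $\tau$ and $\sigma$ as functions of $\beta=\log b$, and recover $\ell$ and $t$ from $d\ell/d\beta=\tau\ell$ and $dt/d\beta=\ell$. The radial and tangential Ricci curvatures are
\begin{equation}
\frac{(n-1)(\tau-1)}{\ell^{2}}\qquad\text{and}\qquad\frac{\tau-1}{\ell^{2}}+(n-2)\frac{1-(b')^{2}}{b^{2}}.\label{eq:cap}
\end{equation}
For $\tau\geq0$ both are at least $-(n-1-\tau)/\ell^{2}$. Moreover
\[
\ell^{2}\left(\dv Z-|Z|^{2}\right)=\frac{d\sigma}{d\beta}+\sigma(n-1-\tau-\sigma).
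\]
So (\ref{eq:goal}) holds if $(\tau,\sigma)$ moves slowly enough along a compact path on which $\tau\geq0$ and
\begin{equation}
a\sigma(n-1-\tau-\sigma)>n-1-\tau.\label{eq:path}
\end{equation}

Initially $(\tau,\sigma)=(0,n-2)$. First decrease $\sigma$ to $(n-1)/2$. During this step $\sigma(n-1-\sigma)\geq n-2$, so (\ref{eq:path}) holds.

Since $a(n-2)>n-1\geq4$, there is $\tau_{0}\in(1,2)$ with $a(n-1-\tau_{0})>4$. Increase $\tau$ from $0$ to $\tau_{0}$, keeping $\sigma=(n-1-\tau)/2$. Again (\ref{eq:path}) holds.

Now keep $\tau=\tau_{0}$. Since $d\log b'/d\beta=1-\tau_{0}<0$, eventually $b'<1$. From then on $\ric\geq(\tau_{0}-1)/\ell^{2}$ by (\ref{eq:cap}). We can therefore decrease $\sigma$ to $0$, with $a|d\sigma/d\beta|<\tau_{0}-1$, and preserve (\ref{eq:goal}).

At this stage $Z=0$, $b''<0$ and $0<b'<1$. Continue $b$ with $b''<0$ up to a zero $t_{1}$, in such a way that $b=R\sin((t_{1}-t)/R)$ near $t_{1}$ for some small $R>0$. Then $|b'|<1$ on this last piece before $t_{1}$, so the piece is a smooth ball with positive Ricci curvature. The resulting closed manifold is $M$, and (\ref{eq:goal}) holds everywhere.
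\end{proof}

\begin{rem}
Together with \cite{AX1}, this determines the admissible constants on every closed manifold of dimension $n\geq5$ with infinite fundamental group, for instance on tori and hyperbolic manifolds. For $a>0$, a metric satisfying (\ref{eq:wpi}) and $\ric>-aq$ for some $q$ exists if and only if $a>\frac{n-1}{n-2}$.
\end{rem}

\end{document}
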